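\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\M{\bar{\mathcal{M}}}
\def\N{\bar{\mathcal{N}}}
\def\E{\mathcal{E}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\al{\boldsymbol{\alpha}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\av}{av}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\theoremstyle{remark}
\newtheorem*{ex}{Example}

\begin{document}

\title[Quantum K-theory and Fermat curves]{Reconstruction of permutation equivariant quantum K-theory from Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classes of semisimple permutation equivariant quantum K-theory, in all genera, are determined by the traces of deck transformations of cyclic covers of the three-pointed line.
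The theorem holds for abstract K-theoretic field theories and has no cohomological counterpart: integrality removes the free $R$-matrix from Teleman's classification.
We recover the $R$-matrix at each root of unity from $p$-adic limits of characters attached to the curves $y^a=x^b+1$, and deduce that the $R$-matrices at different roots of unity are glued together by the Habiro ring.
In the appendix, we obtain in this way the Frobenius-twisted gluing condition of Garoufalidis, Scholze, Wheeler and Zagier.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Our goal is to recover K-theoretic Gromov-Witten invariants of every genus from invariants of fixed curves.
Givental's Quantum Hirzebruch-Riemann-Roch theorem \cite{perm9} expresses them through cohomological invariants of all genera, and Tang \cite{Tang1,Tang2} used the Ancestor-Descendant correspondence to reconstruct them inside K-theory for $g=0,1$.
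The model for a result in all genera is the Givental-Teleman theorem \cite{Giv01,Tel}.
It describes a semisimple cohomological field theory (CohFT) by its Frobenius algebra and a matrix series $R(z)$, on which the Frobenius algebra imposes only a symplectic condition.
We show that this freedom is absent in K-theory.
Once the Frobenius algebra records automorphisms of curves, it determines the whole theory.

\subsection{Definition of K-field theories}
\

Let $\Lambda$ be a $\lambda$-ring which is an integral domain of characteristic $0$.
We call it \emph{$p$-separated} if $\bigcap_n p^n\Lambda=0$.
Set $\Lambda_\mu=\Lambda\otimes\Z[\mu_\infty]$ and $\Bbbk=\Lambda_\mu\otimes\Q$, with the Adams operations $\Psi^r$ acting on $\Lambda$ only.
Let $V$ be a free $\Lambda$-module of finite rank, with a perfect symmetric pairing $\eta$ and a vector $\one$.
Set $V_r=\Bbbk\otimes_{\Psi^r,\Lambda}V$, with the induced pairing $\eta_r$.
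We denote the image in $V_r$ of $v\in V$ again by $v$.

A \emph{pair} $(C,h)$ is a family of stable marked curves, possibly disconnected, over a complex Deligne-Mumford stack $B$ of finite type, together with a fiberwise automorphism $h$ that may permute the marked points.
The $h$-orbits $o$ of marked points are labeled.
A \emph{K-field theory} assigns to each pair a linear map
\[\Omega(C,h):\ \bigotimes_o V_{|o|}\to H^{even}(B;\Bbbk).\]
These maps are compatible with isomorphisms and base change, are multiplicative in disjoint unions, and satisfy four axioms.

\begin{itemize}
\item[(A)] If $C=C_1\sqcup hC_1\sqcup\cdots\sqcup h^{r-1}C_1$, then $\Omega(C,h)=\Psi^r\Omega(C_1,h^r)$ on inputs from $V$. Here $\Psi^r$ acts on $H^{2j}(B;\Q)$ as $r^j$.
\item[(G)] Let $\tilde C$ be the normalization of $C$ along an orbit of $r$ nodes whose branches form two orbits. Then $\Omega(C,h)(\cdots)=\Omega(\tilde C,h)(\cdots,\eta_r^{-1})$.
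\item[(U)] If $C'$ is obtained by forgetting an orbit and stabilizing, then $\Omega(C,h)(\cdots,\one)=\Omega(C',h)(\cdots)$. If $C=\PP^1$ is marked by two fixed points and one more orbit, then $\Omega(C,h)(v,w,\one)=\eta(v,w)$.
\item[(I)] Given $g$, $n=n_1+\cdots+n_s$ and $v_1,\dots,v_s\in V$, there is a class $\E\in K^0([\M_{g,n}/\prod S_{n_i}])\otimes\Lambda$ with the following property. For every connected pair of genus $g$ whose marked points are divided into $h$-invariant parts of sizes $n_i$, the value of $\Omega(C,h)$ with input $v_i$ at each orbit of the $i$-th part is $\ch\tr_h\E$.
\end{itemize}

Here $K^0$ is the topological K-group of orbi-bundles, and $\tr_h\E=\sum_\lambda\lambda\,\E_\lambda$ is the sum over eigenbundles.
For $h=1$ the axioms give a CohFT with unit, so $V$ is a Frobenius algebra over $\Lambda$.
Let $H\in V$ be its handle element, the image of $\eta^{-1}$ under multiplication.
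We call $\Omega$ \emph{semisimple} if $H$ is invertible.

\subsection{Reconstruction theorem in all genera}
\

Let $C$ be a smooth connected curve $y^m=x^\alpha(1-x)^\beta$, that is, a cyclic cover of the line branched at most over $0,1,\infty$.
It is a quotient of a Fermat curve.
Mark these three fibers, and let $h$ generate the deck group.
We call the trilinear forms $\Omega(C,h)$ the \emph{Fermat traces} of $\Omega$.
The base $B$ is a point here, and for $m=1$ we get the structure constants of $V$.

\begin{thm}
Suppose that $\Lambda$ is $p$-separated for some prime $p$.
Then a semisimple K-field theory over $\Lambda$ is determined by its Fermat traces.
\end{thm}

Axiom (I) is essential.
Rescaling $H^{2j}$ by $t^j$, for any $t\in\Q$, preserves the other axioms and the Fermat traces.

The main example is the following.
Let $X$ be a smooth projective variety with an action of a torus $T$, possibly trivial.
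Assume that $K_T(X)$ is free of finite rank over $K_T(pt)$, and that the class of the diagonal comes from $K_T(X)^{\otimes2}$.
Let $\Lambda_0=K_T(pt)[[Q_1,\dots,Q_\rho]]$ be the Novikov ring, where $Q^d$ records the degrees of $d$ on a set of ample divisors.
Pushing virtual structure sheaves forward to $\M_{g,n}$ defines a K-field theory $\Omega^X$ over $\Lambda_0$ (Proposition 1.1).
Its Fermat traces are super-traces of $h$ on spaces of stable maps whose stabilized domain is the fixed curve $C$.

\begin{cor*}
Suppose that the quantum K-ring of $X$ is semisimple over the fraction field of $\Lambda_0$.
Then all permutation equivariant ancestor invariants of $X$ are determined by the Fermat traces.
All descendant invariants with $2g-2+n>0$ are determined by these traces and the $2$-point invariants of genus $0$.
\end{cor*}

The assumptions hold whenever $X^T$ is finite, for instance for flag varieties and toric manifolds.

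\subsection{A $p$-adic formula for the $R$-matrix}
\

Fix a semisimple theory and $m\geq1$.
The cyclic covers of degree $m$ of the three-pointed line define a $\Z/m$-graded Frobenius algebra $W=\bigoplus_\alpha W_\alpha$, with trace $\theta$ and with $W_0=V_m$ (Section 1.4).
The classes on the moduli of all $\Z/m$-covers are given by a graph sum with an $R$-matrix $\bigoplus_\alpha R_\alpha(z)$ (Section 2).
Each $\zeta$ of order $m$ singles out the summand $W_\zeta=V_1$ that belongs to fixed points with cotangent eigenvalue $\zeta$.
We write $R_\zeta$ for the corresponding block.

Fix an odd integer $a\geq1$, vectors $v_0,\dots,v_a\in V$ and an idempotent $e\in V$, and set $u=eH^{(1-a)/2}$.
For $\zeta$ of order $m$ prime to $a$, define
\[Z_\zeta(z)=\theta\Big(u\cdot R_{\zeta^{-1}}(-mz)v_0\cdot\prod_{i=1}^a R_{\zeta^a}(amz)v_i\Big)\in\Bbbk[[z]],\]
where $u$ is placed in $W_0$.

For $b$ prime to $a$, let $C_b$ be the smooth projective curve $y^a=x^b+1$.
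Mark the point $P_0$ at infinity, the points $P_1,\dots,P_a$ with $x=0$, and the $b$ points with $y=0$.
Identify the cyclic group of order $b$ that rescales $x$ with $\mu_b$, so that $q\in\mu_b$ acts on the cotangent line at $P_0$ as $q^{-1}$.
It then acts as $q^a$ at $P_1,\dots,P_a$.
Take the class $\E$ of axiom (I) with input $v_i$ at $P_i$ and $u$ at the last $b$ points.
Its fiber at $C_b$ has a character
\[\Phi_b(q)\in\Lambda[q]/(q^b-1).\]

\begin{thm}
For $\zeta\in\mu_b$ we have $\Phi_b(\zeta)=Z_\zeta(0)$.
Moreover, fix a prime $p\nmid a$, an integer $b_0$ prime to $a$, $\zeta\in\mu_{b_0}$ and $j\geq1$.
Then there is a constant $c$ such that for all $n$,
\[\Big(q\frac{d}{dq}\Big)^j\Phi_{b_0p^n}(\zeta)-Z_\zeta^{(j)}(0)\ \in\ p^{n-c}\,\Lambda_\mu\otimes\Z_{(p)}.\]
\end{thm}

The derivative of $\Phi_b$ is well defined modulo $b$, so the statement makes sense.

\subsection{The Habiro ring}
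\

Let $\hat\Lambda_a=\varprojlim\Lambda[1/a][q]/(q^b-1)^J$, where the limit is over all $J$ and all $b$ prime to $a$.
This is Habiro's cyclotomic completion \cite{Hab} at the roots of unity of order prime to $a$.

\begin{thm}
\
\begin{enumerate}
\item There is an element $Z\in\hat\Lambda_a$ with $Z(\zeta e^z)=Z_\zeta(z)$ for every $\zeta$ of order prime to $a$.
\item If $\Lambda$ is $p$-separated for every prime $p$ dividing the order of $\zeta$, then $R_\zeta$ is determined by the ordinary CohFT $\Omega(\cdot,1)$.
\end{enumerate}
\end{thm}

When $X^T$ is finite, part (2) applies to all $\zeta$.
The non-permutable theory then determines every $R_\zeta$ by analytic continuation in $q$.

We do not determine which collections of Fermat traces come from a K-field theory, and we do not evaluate these traces for particular varieties.

\subsection{Related work}
\

Section 2 uses Teleman's theorem and adapts his stratification argument \cite{Tel} to the equivariant CohFTs of Jarvis, Kaufmann and Kimura \cite{JKK}.
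The organization of quantum K-theory by roots of unity and cyclic covers follows \cite{perm9}.
The idea of detecting tautological classes on finite cyclic subgroups of mapping class groups appears in the work of Akita, Kawazumi and Uemura \cite{AKU} and of Galatius, Madsen and Tillmann \cite{GMT}.
Theorem 2 resembles Ohtsuki's extraction of a power series from quantum invariants \cite{Oht}, and Ihara's interpolation of Jacobi sums along a tower of Fermat curves \cite{Iha}.
Part (2) of Theorem 3 uses Habiro's continuation argument.
The combination $f(q^a)^af(q^{-1})$ is part of the definition of Habiro modules in \cite{GSWZ}, and here it arises as the ramification type of $C_b$.
Traces on fixed curves are akin to the Seifert partition functions of \cite{CKW}, and for $a=1$ to the quantum Adams operations of \cite{BL}.

\section{Basic properties}

\subsection{Extension of scalars}

\begin{lemma}
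A K-field theory extends along any homomorphism $\Lambda\to\Lambda'$ of $\lambda$-rings as above.
\end{lemma}

\begin{proof}
Only (I) needs an argument.
For $c\in\Lambda'$, set $c^{\otimes n}=\sum_\nu s_\nu(c)[\nu]$, where $s_\nu$ are the Schur operations and $[\nu]$ the irreducible representations of $S_n$.
A permutation with cycle lengths $r_1,r_2,\dots$ has trace $\prod\Psi^{r_i}(c)$ on $c^{\otimes n}$.
Suppose that a part with $n$ points carries the input $\sum c_i\phi_i$, with $\phi_i\in V$.
For each decomposition $n=\sum n_i$, take the class $\E$ with inputs $\phi_i$, multiply it by $\bigotimes c_i^{\otimes n_i}$, and induce from $\prod S_{n_i}$ to $S_n$.
The trace of $h$ on the sum of these classes is a sum over the $h$-invariant colorings of the $n$ points.
This is the multilinear expansion of $\Omega(C,h)$.
\end{proof}

\subsection{Quantum K-theory}
\

Let $X$ be as in the introduction and $V=K_T(X)\otimes\Lambda_0$.
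Write $(v,w)=\chi(X,v\otimes w)$, and let $\eta(v,w)=(v,w)+\sum_dQ^d\langle v,w\rangle_{0,2,d}$ be the quantum metric \cite{WDVV}.
Consider the $S_n$-equivariant class
\[\sum_dQ^d\,(st\times ev)_*\mathcal{O}^{vir}_{g,n,d}\quad\text{on}\quad\M_{g,n}\times X^n.\]
Multiplying it by $\boxtimes_i v_i^{\boxtimes n_i}$ and pushing forward along $X^n$ gives a class $\E$.
It lies in $K^0\otimes\Lambda_0$, because the K-group of a compact orbifold is finitely generated.
The power operation $v\mapsto v^{\boxtimes r}$ is additive modulo classes induced from proper subgroups of $\Z/r$, and a generator has trace zero on those.
So $\ch\tr_h\E$ is additive and $\Psi^r$-semilinear in the input at an orbit of length $r$.
This defines $\Omega^X$ on connected pairs.
For disconnected curves we take exterior products of the classes above.

\begin{prop}
$\Omega^X$ is a K-field theory over $\Lambda_0$.
\end{prop}

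\begin{proof}
Axiom (I) holds by construction.
Axiom (A) is the usual formula $\tr_h(\E^{\otimes r})=\Psi^r\tr_{h^r}\E$ for a cyclic permutation of factors.

The remaining axioms come from those of virtual structure sheaves \cite[Section 3]{Lee}.
These are obtained by base change from canonical statements on stacks of prestable curves, and so they hold equivariantly.
The first half of (U) is the fundamental class axiom.

For (G), consider the divisor of stable curves with a given node.
Its preimage among prestable curves is locally $s_1\cdots s_k=0$, where the $s_i$ smooth the nodes of the chain contracted to the given one.
Resolve its structure sheaf by those of the intersections of its branches, as in \cite{WDVV}.
For an orbit of $r$ nodes, take the tensor product of these resolutions.
By assumption $h$ reverses no chain, so it just permutes the factors.
A term contributes to the trace only if its $r$ chains are of the same type, and they then contribute $\Psi^r$ of one chain, as in \cite[Section 2.2]{Tang1}.
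Let $\eta_0$ be the classical pairing and $\eta=\eta_0+A$.
The sum over chains is $\Psi^r(\eta_0^{-1}-\eta_0^{-1}A\eta_0^{-1}+\cdots)=\eta_r^{-1}$.

For the second half of (U), forget the orbit with input $\one$.
What remains is the trace of a rotation $q$ on the space of stable maps to $X\times\PP^1$ of degree $(d,1)$, with marked points over $0$ and $\infty$.
By localization with respect to $\C^*$, it equals $(S^{-1}(q)v,S^{-1}(q^{-1})w)$, where
\[S^{-1}(q)v=v+\sum_{d,i}Q^d\Big\langle v,\frac{\phi_i}{1-qL}\Big\rangle_{0,2,d}\phi^i\]
for dual bases $\phi_i,\phi^i$.
This is $\eta(v,w)$, since $S$ is symplectic \cite[Section 1.4]{Tang1}.
\end{proof}

\subsection{Reduction to cyclic covers}
\

Fix $m$ and $\al=(\alpha_1,\dots,\alpha_n)\in(\Z/m)^n$ with sum zero.
Let $\N_{g,\al}$ be the stack of balanced admissible $\Z/m$-covers, not necessarily connected, of stable curves of genus $g$, with monodromy $\alpha_i$ at the $i$-th marked point \cite{ACV}.
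It is smooth and proper, with normal crossing boundary.
The map $\pi:\N_{g,\al}\to\M_{g,n}$ is flat and quasi-finite of degree $m^{2g-1}$.
Write $\mathcal{N}_{g,\al}$ for the locus of smooth covers.
The classes $\psi_i$ and the Arbarello-Cornalba classes $\kappa_j$ are always pulled back along $\pi$.

Marking all $n$ fibers turns the universal cover into a pair, with $h=1\in\Z/m$.
So we have classes
\[\Omega_{g,\al}:\ W_{\alpha_1}\otimes\cdots\otimes W_{\alpha_n}\to H^*(\N_{g,\al};\Bbbk),\qquad W_\alpha=V_{\gcd(\alpha,m)},\]
which we call the classes of \emph{level} $m$.
Let $\eta$ also denote the pairing of $W_\alpha$ with $W_{-\alpha}$.
By (G), the restriction to a node of monodromy $\alpha$ is the contraction with $\eta^{-1}_\alpha\in W_\alpha\otimes W_{-\alpha}$.

\begin{lemma}
A K-field theory is determined by $\eta$ and by the classes $\Omega_{g,\al}$ of all levels with $n\geq1$.
\end{lemma}

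\begin{proof}
By (A) it suffices to treat connected pairs.
Their moduli stack is finite \'etale over the inertia stack of $[\M_{g,n}/S_n]$, so each of its components $\mathcal{S}$ is smooth and proper.

Take $(C,h)\in\mathcal{S}$.
At each node whose branches are exchanged by a power of $h$, insert a line attached at $0,\infty$ and marked at $\pm1$.
Extend $h$ so that its least positive power preserving this line acts as $x\mapsto1/x$.
Now no node has its branches exchanged.
Normalize all unbalanced nodes.
On the resulting curve, a power of $h$ that is trivial on an irreducible component is trivial on the adjacent ones.
Mark all smooth points with nontrivial stabilizer in the group acting faithfully on their component, and at least one point of each connected component, together with their orbits.
Then each orbit of connected components is a point of some $\N_{g',\al}$.

These operations can be reversed in families, once points are chosen in the fibers to be glued.
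We obtain a map $\mathcal{S}'\to\mathcal{S}$ whose image contains $(C,h)$, where $\mathcal{S}'$ is a component of a finite cover of a product of stacks $\N$.
By (G) and (U), the pull-back of $\Omega$ to $\mathcal{S}'$ is determined by the given data.
Countably many such closed images cover $\mathcal{S}$, so one of the maps is surjective.
It is then injective on rational cohomology.
\end{proof}

\subsection{Frobenius algebras of level $m$}
\

Define a graded product on $W=\bigoplus_{\alpha\in\Z/m}W_\alpha$ by $\eta(w_1w_2,w_3)=\Omega_{0,(\alpha_1,\alpha_2,\alpha_3)}(w_1,w_2,w_3)$.
It is commutative by naturality, and associative because $\N_{0,\al}$ is connected.
By (U) and (A) it has unit $\one\in W_0$, and $V\to W_0$ is a ring homomorphism.
Set $\theta(w)=\eta(w,\one)$.
By (A), the algebras $W$ of all levels are determined by the Fermat traces.

From now on $\Omega$ is semisimple.
The ring $\Bbbk$ is reduced, so identities can be checked after all homomorphisms from $\Bbbk$ to algebraically closed fields $F$.

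\begin{lemma}
The algebra $W\otimes F$ is a product of copies of $F[x]/(x^m-1)$, with $x$ of degree $1$.
The part of $\Omega_{g,\al}(w_1,\dots,w_n)$ of cohomological degree $0$ is $\theta(H^gw_1\cdots w_n)$.
\end{lemma}

\begin{proof}
We work over $F$.
The trace form of $W_0$ is $\theta(Hvw)$, which is nondegenerate.
So $W_0=\bigoplus Fe_i$ for idempotents $e_i$.
If $0\neq v\in e_iW_\alpha$, then there is $w\in e_iW_{-\alpha}$ with $\theta(vw)\neq0$, and we may assume that $vw=e_i$.
Multiplication by $w$ embeds $e_iW_\alpha$ into $Fe_i$.
Since $\dim W_\alpha=\dim W_0$, every $e_iW_\alpha$ is a line spanned by an invertible element of $e_iW$.
This proves the first claim.

It follows that the product of the two factors of $\eta_\alpha^{-1}$ is $\sum e_i/\theta(e_i)=H$ for every $\alpha$.
Each component of $\N_{g,\al}$ contains a cover of an irreducible rational curve with $g$ nodes.
Applying (G) to it gives the second claim.
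\end{proof}

\section{A graph sum on the moduli of cyclic covers}

\subsection{Statement of the formula}
\

Let $R(z)=\bigoplus R_\alpha(z)\in1+z\End(W)[[z]]$ satisfy $R(z)R^*(-z)=1$.
Define $s_j\in W_0$ by $R(z)\one=\exp(-\sum_{j\geq1}s_jz^j)$.
Let $\iota_k:\N^{(k)}\to\N_{g,\al}$ be the stack of covers with $k$ distinct ordered and oriented nodes of the base curve.
Cutting the base curve at these nodes gives a graph.
Let $\mathrm{Cont}_k$ be the contraction of the following tensors along this graph.
\begin{itemize}
\item A vertex of genus $\gamma$ carries $w_1\otimes w_2\otimes\cdots\mapsto\theta(H^\gamma e^{\sum s_j\kappa_j}w_1w_2\cdots)$.
\item The $i$-th leg carries $R(\psi_i)$.
\item An edge with monodromy $\alpha$ of order $\nu$ carries
\[\nu\cdot\frac{\eta_\alpha^{-1}-(R(\psi')\otimes R(\psi''))\eta_\alpha^{-1}}{\psi'+\psi''}.\]
\end{itemize}

\begin{prop}
For each $m$ there is a unique such $R$ for which, whenever $n\geq1$,
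\begin{equation}\label{graph}
\Omega_{g,\al}=\sum_{k\geq0}\frac1{2^kk!}\,\iota_{k*}\mathrm{Cont}_k.
\end{equation}
In particular, on $\mathcal{N}_{g,\al}$ we have
\begin{equation}\label{open}
\Omega_{g,\al}(w_1,\dots,w_n)=\theta\Big(H^ge^{\sum s_j\kappa_j}\prod_iR(\psi_i)w_i\Big).
\end{equation}
\end{prop}

We use two known results.
The first is Teleman's theorem \cite{Tel}, in the form given in \cite[Section 1.3]{Pan}: a semisimple CohFT with unit on $\M_{g,n}$ is the graph sum above, with all $\nu=1$, for a unique symplectic $R$.
The second is the computation of stable cohomology \cite{Loo,MW}: given $d$, for all large $\gamma$ and all $n$ the map
\begin{equation}\label{stable}
\Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]\to H^*(\mathcal{M}_{\gamma,n};\Q)
\end{equation}
is an isomorphism in degrees $\leq d$.

Take $\al=(\alpha,-\alpha)$ and $g$ large in \eqref{open}, and set $\kappa_j=\psi_2=0$.
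This leaves $\eta(H^gR_\alpha(\psi_1)w_1,w_2)$.
So $R_\alpha$ can be read off from any one component of each $\mathcal{N}_{g,(\alpha,-\alpha)}$.
In particular it is unique.

\subsection{Covers with many branch points}
\

Write $1^\ell$ for $\ell$ marked points of monodromy $1$.

\begin{lemma}
Let $\gamma\geq2$ and $n\geq1$.
Let $Y$ be the stack of covers in $\mathcal{N}_{\gamma,(\beta_1,\dots,\beta_n,1^\ell)}$ with a chosen point in each of the first $n$ marked fibers.
Then $H^i(\mathcal{M}_{\gamma,n+\ell};\Q)\to H^i(Y;\Q)$ is an isomorphism for $i<\ell/2$.
\end{lemma}

\begin{proof}
The direct image of $\C_Y$ on $\mathcal{M}_{\gamma,n+\ell}$ is a local system $\C\oplus\mathbb{L}$.
A fiber of $\mathcal{M}_{\gamma,n+\ell}\to\mathcal{M}_{\gamma,n}$ is the ordered configuration space $\mathrm{Conf}_\ell(\Sigma)$ of a surface $\Sigma$ with $n$ punctures.
By the Leray spectral sequence, it suffices to show that $\mathbb{L}$ has no cohomology on this fiber in degrees $<\ell/2$.

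Two pointed covers with the same branch data differ by an unramified pointed cover.
Those are classified by $H^1_c(\Sigma;\Z/m)=H_1(\Sigma;\Z/m)$.
So the set of pointed covers over a given configuration is a torsor under a quotient $\Gamma$ of $H_1(\Sigma;\Z/m)$.
Dragging a branch point of monodromy $1$ along a loop reglues the sheets across this loop, and so translates the torsor by its class.
Such motions generate $\pi_1\mathrm{Conf}_\ell(\Sigma)$.
Hence $\mathbb{L}$ restricts to $\bigoplus_\chi\chi^{\boxtimes\ell}$, where $\chi$ runs over the nontrivial characters of $\Gamma$, viewed as local systems on $\Sigma$.

Consider the inclusion $\mathrm{Conf}_\ell(\Sigma)\subset\Sigma^\ell$.
The $t$-th direct image of $\C$ is a sum of constant sheaves on the diagonals given by partitions with $\ell-t$ blocks \cite{Tot}.
If such a partition has $s$ singletons, then $t\geq(\ell-s)/2$.
Since $H^0(\Sigma;\chi)=0$, the cohomology of this diagonal with coefficients in $\chi^{\boxtimes\ell}$ vanishes below degree $s$.
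So all terms of the Leray spectral sequence of the inclusion have total degree at least $\ell/2$.
\end{proof}

\subsection{Proof of Proposition 2.1}
\

Let $\av=m^{1-2g}\pi_*$ be the average over the fibers of $\pi$.
The classes $m^g\av\Omega_{g,\al}$, extended by zero when $\sum\alpha_i\neq0$, form a CohFT with unit on $W$ (cf.\ \cite{JKK}).
Indeed, by flatness the average over a nodal curve is computed by counting the covers of a nearby smooth curve.
These restrict with equal frequency to all covers of the surface cut along the vanishing cycle.
The monodromy of this cycle is forced if it is separating, and otherwise takes each value with frequency $1/m$.
This gives the gluing axioms, and (U) gives the unit axiom.

By Lemma 1.3, Teleman's theorem applies over every field $F$.
It gives a series $R$ for which $\av\Omega_{g,\al}$ equals the right side of \eqref{open} on $\mathcal{M}_{g,n}$.
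Reading off $R$ from the averages with $n=2$, as above, shows that it preserves the grading and is defined over $\Bbbk$.

Let $\Omega'$ be the right side of \eqref{graph}.
The boundary divisor of a node with monodromy of order $\nu$ has normal class $-(\psi'+\psi'')/\nu$.
On this divisor, the terms that do not select the node contract the two branches with $\eta_\alpha^{-1}$.
By the self-intersection formula, the terms that select it contribute $(R(\psi')\otimes R(\psi''))\eta_\alpha^{-1}-\eta^{-1}_\alpha$.
So $\Omega'$ obeys the same gluing rule as $\Omega$.
By Lemma 2.1, a class of degree $<\ell/2$ on $\mathcal{N}_{\gamma,(\beta_1,\dots,\beta_n,1^\ell)}$ equals its average.
So $\Omega=\Omega'$ there in these degrees.

We work over $F$, and prove that $D=\Omega-\Omega'$ vanishes on $\N_{g,\al}$ by induction on $2g-2+n$.
Let $d=6g-6+2n$, and ignore cohomology of degree $>d$.
Choose $\ell>2d$ divisible by $m$, and $\gamma>g+1$ so large that \eqref{stable} applies in all genera $\geq\gamma$.
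Let
\[U\subset\N_{g+\gamma,(\al,1^\ell)}\]
be the open set where the last $\ell+1$ marked points of the base curve lie on a component of geometric genus $\gamma'\geq\gamma$.
Call it the main component, and let $n'$ be the number of special points on its normalization.

Stratify $U$ by the value of $(2\gamma'+n',\gamma')$, ordered lexicographically.
Smoothing a node on the main component increases this value, and smoothing another node does not change it.
So the strata are smooth, their unions from the top down are open, and their normal bundles are sums of the smoothing lines of the nodes on the main component.
Each stratum has a finite surjection from a union of products $Y\times Y'$.
Here $Y$ is as in Lemma 2.1, and $Y'$ is a finite cover of a product of stacks $\N$, one for each connected component of the rest of the base curve.
By Lemma 2.1 and \eqref{stable},
\[H^*(Y\times Y')=H^*(Y')[\kappa_j,\psi_i].\]
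Up to a constant, the Euler class of the normal bundle is a product of factors $\psi'+\psi''$, each monic in a variable $\psi'$ from $Y$.
So it is not a zero divisor in our range of degrees.
By the Gysin sequences, a class on one of the open unions above vanishes if it vanishes on each of its strata.

The lowest stratum $S_0$ has $\gamma'=\gamma$ and $n'=\ell+2$.
There the main component has a single node, and $Y'$ covers $\N_{g,\al}$.
On every other stratum, each factor of $Y'$ has a smaller value of $2g-2+n$.
So $D$ vanishes on these strata, by the gluing rule, the induction hypothesis, and the equality $\Omega=\Omega'$ on $Y$.
Hence $D$ vanishes on $U\setminus S_0$, and $D|_U$ is a push-forward from $S_0$.
Its restriction to $S_0$ is therefore divisible by $\psi_n+\psi'$, where $\psi_n$ comes from $Y'$ and $\psi'$ from $Y$.

Put an invertible element $x\in W_1$ at the last $\ell$ points.
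By the gluing rule, this restriction is $D_{g,\al}(w_1,\dots,w_{n-1},Mw_n)$, where $M\in\End(W_{\alpha_n})\otimes H^*(Y)$ has the invertible constant term $H^\gamma x^\ell$.
Substitute $\psi'=-\psi_n$, and set the other generators of $H^*(Y)$ to zero.
The restriction becomes zero, while $M$ stays invertible.
So $D_{g,\al}=0$.
\qed

\section{Characters of Fermat curves}

In this section, we prove Theorem 2.
Let $\zeta\in\mu_b$ have order $m$, and set $N=b/m$.
The quotient $C_b/\mu_m$ is the curve $y^a=\xi^N+1$, with $\xi=x^m$, of genus
\[g=(a-1)(N-1)/2.\]
The pair $(C_b,\zeta)$ has $a+1$ marked fixed points and $N$ marked free orbits.
Let $\al$ be its monodromy type, and let
\[\mathcal{X}=[\N_{g,\al}/S_N],\]
where $S_N$ renumbers the free orbits.
The action of $\mu_b$ on $C_b$ defines a map $f:B\mu_b\to\mathcal{X}$.

We want to pull \eqref{graph} back along $f$.
That identity holds in rational cohomology, while $B\mu_b$ has only torsion cohomology in positive degrees.
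So we must control the torsion of $\mathcal{X}$ that $f$ can see.
Fix $a,m,p,b_0$ and $j\geq1$, and let $b=b_0p^n$.
The word \emph{bounded} means bounded independently of $n$, which we may assume to be large.
Integral homology and cohomology of a stack are those of its homotopy type.

\subsection{A bound on torsion}

\begin{lemma}
There is a constant $c$, independent of $n$, such that $p^c$ annihilates
\[f_*:H_{2j-1}(B\mu_b;\Z_{(p)})\to H_{2j-1}(\mathcal{X};\Z_{(p)}).\]
Consequently $p^cf^*$ annihilates the torsion of $H^{2j}(\mathcal{X};\Z_{(p)})$.
\end{lemma}

\begin{proof}
We put $C_b$ in a compact family of dimension $j$ in which it is the only point whose stabilizer has a large $p$-part.

Consider the $\mu_m\times\mu_a$-covers of the $\xi$-line
\[x^m=\xi,\qquad y^a=\phi(\xi)=\xi^N+c_{N-1}\xi^{N-1}+\cdots+c_1\xi+c_0,\]
where $\xi\phi(\xi)$ has simple roots, with a chosen point $y=y_0$ over $\xi=0$.
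Thus $c_0=y_0^a$.
Since $a$ and $b$ are coprime, all isomorphisms between them are rescalings $(x,y)\mapsto(s^ax,s^by)$.
So their moduli stack is open in $[\C^N/\C^*]$, where $y_0$ has weight $b$ and $c_i$ has weight $am(N-i)$ for $i\geq1$.
Let $\mathcal{P}$ be its compactification by admissible covers of stable rational curves, marked by $0$, $\infty$ and the $N$ unordered roots of $\phi$.
The chosen point orders the fiber over $0$.
So retaining only the action of $\mu_m$ gives a map $\mathcal{P}\to\mathcal{X}$.

Fix a set $I$ of $j$ positive integers prime to $p$.
For large $n$ we have $p\mid N$ and $N>\max I$.
Let $\mathcal{B}\subset\mathcal{P}$ be the closure of the locus where $c_i=0$ for all $i\notin I\cup\{0\}$.
It contains the point $P=C_b$, near which it is $[\C^j/\mu_b]$.
We claim that the stabilizers of all other points of $\mathcal{B}$ have bounded $p$-part.

Given a point of $\mathcal{B}$, contract its base curve to the component containing $\infty$, with the image of the marked point $0$ as the origin.
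The images of the $N$ roots define a monic polynomial $\phi\neq\xi^N$, up to rescaling $\xi$.
This is a morphism on the moduli space (Kapranov's map), so we still have
\[\phi=\xi^N+\sum_{i\in I}c_i\xi^i+c_0.\]
If $c_i=0$ for all $i\in I$, then $c_0\neq0$, the base curve is smooth, and the point is $P$.
Otherwise the group of rescalings preserving $\phi$ has order dividing some $N-i$, which is prime to $p$.

A root of $\phi$ of multiplicity $k$ is a root of $N\phi-\xi\phi'$ of multiplicity at least $k-1$.
The latter polynomial is nonzero and has degree at most $\max I$.
So at most $2\max I+2$ marked points lie off the component containing $\infty$.
This bounds the number of components of the base curve, and the number of its automorphisms that are trivial on that component.
Finally, an automorphism of the cover over the identity of the base is given by one element of $\mu_m\times\mu_a$ for each component.
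The claim follows.

Remove a small open ball around $P$ from $\mathcal{B}$, and call the result $\mathcal{B}^*$.
Its boundary is $\partial=[S^{2j-1}/\mu_b]$.
Write $|\cdot|$ for coarse spaces, and take homology with coefficients in $\Z_{(p)}$.
The group $H_{2j-1}(|\partial|)$ is generated by the fundamental class, which bounds the fundamental chain of $|\mathcal{B}^*|$.
So $H_{2j-1}(\partial)$ maps into the kernel of $H_{2j-1}(\mathcal{B}^*)\to H_{2j-1}(|\mathcal{B}^*|)$.
By the claim, the positive degree homology of all stabilizers in $\mathcal{B}^*$ is killed by a bounded power of $p$.
By the Leray spectral sequence, so is this kernel.
The sphere bundle $\partial\to B\mu_b$ is surjective on $H_{2j-1}$, and its composite with $f$ is homotopic to $\partial\to\mathcal{B}^*\to\mathcal{X}$.
This proves the first statement.

The second follows because the torsion of $H^{2j}$ is naturally $\mathrm{Ext}(H_{2j-1},\Z_{(p)})$.
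\end{proof}

\subsection{Proof of Theorem 2}
\

The choice of $u$ gives $H^gu^N=u$.
So by Lemma 1.3,
\[\Phi_b(\zeta)=\theta(u\,v_0\cdots v_a)=Z_\zeta(0).\]

For $j\geq1$, we lift the parts of degree $2j$ of both sides of \eqref{graph}, with inputs $v_0,\dots,v_a,u,\dots,u$, to $H^{2j}(\mathcal{X};\Z)\otimes\Lambda_\mu$.
Let $\epsilon=c_1(q)$, so that $H^{2j}(B\mu_b;\Z)=(\Z/b)\,\epsilon^j$.

\medskip\noindent\emph{The left side.}
The class $\E$ that defines $\Phi_b$ pulls back to $\mathcal{X}$, where it splits into eigenbundles $\E_\lambda$ of the deck transformation.
The Newton class $\mathrm{ne}_j=j!\ch_j$ is an integer polynomial in Chern classes, and it is additive in integral cohomology.
So $A=\sum_\lambda\lambda\,\mathrm{ne}_j(\E_\lambda)$ lifts $j!$ times the left side.
The character $q^k$ has eigenvalue $\zeta^k$ and Newton class $k^j\epsilon^j$.
Hence
\begin{equation}\label{left}
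f^*A=\Big(q\frac d{dq}\Big)^j\Phi_b(\zeta)\cdot\epsilon^j.
\end{equation}

\medskip\noindent\emph{The right side.}
At each free orbit write $R(\psi)u=u+(R(\psi)-1)u$, and expand.
Let $\mathcal{X}^{(k,l)}\to\mathcal{X}$ parametrize $k$ ordered oriented nodes of the base curve and $l$ distinct ordered free marked orbits.
This is a finite representable map of smooth stacks, so it has an integral push-forward.
The right side becomes a sum of push-forwards from components of the $\mathcal{X}^{(k,l)}$ with $k+l\leq j$, of monomials in $\psi$ and $\kappa$ classes multiplied by coefficients.

Each coefficient is the value of one of finitely many multilinear forms, independent of $n$, on vectors $H^{g'}u^{N'}$.
There is one such vector for each vertex, where $g'$ is its genus and $N'$ is the number of its legs that carry just $u$.
These vectors come from $V$.
So there is an integer $D>0$, independent of $n$, such that all coefficients lie in $D^{-1}\Lambda_\mu$.
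The expansion thus defines an integral lift $A'$ of $D\cdot j!$ times the right side.

We compute $f^*A'$ term by term.
\begin{itemize}
\item The terms with $k>0$ give zero, since $C_b$ is smooth.
\item The terms with $k=0$ and $l>0$ give transfers from $B\mu_m$, since $\mu_b/\mu_m$ permutes the $N$ orbits freely. They are killed by $m$.
\item The classes $\kappa_i$ with $i\geq1$ give zero. Indeed, the log canonical bundle of $C_b/\mu_m$ is equivariantly pulled back from that of the $y$-line, marked at $0,\infty$ and $y^a=1$. The group acts trivially there, so the square of its Chern class vanishes.
\item We have $f^*\psi_0=-m\epsilon$, and $f^*\psi_i=am\epsilon$ for $1\leq i\leq a$.
\end{itemize}
Using $H^gu^N=u$ once more, we get
\begin{equation}\label{right}
m\,f^*A'=mD\,Z_\zeta^{(j)}(0)\cdot\epsilon^j.
\end{equation}

By Proposition 2.1, $DA-A'$ vanishes rationally.
Since $\Lambda_\mu$ is flat over $\Z$, it is a $\Lambda_\mu$-linear combination of torsion classes.
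Lemma 3.1, together with \eqref{left} and \eqref{right}, gives
\[p^c\,mD\left(\Big(q\frac d{dq}\Big)^j\Phi_b(\zeta)-Z_\zeta^{(j)}(0)\right)\in b\,\Lambda_\mu\otimes\Z_{(p)}.\]
Enlarging $c$ proves the theorem.
\qed

\begin{ex}
The square of the determinant of the Hodge bundle is a K-field theory over $\Z$, with $V=\Z$ and $H=1$.
The characters of $\mu_b$ on the differentials of $C_b$ are $q^{-k}$, where $k$ runs over the gaps of the semigroup generated by $a$ and $b$.
Summing the gaps gives
\[\Phi_b=q^{-(a-1)(b-1)(2ab-a-b-1)/6}.\]
Letting $b$ tend to $0$ $p$-adically, Theorem 2 at $\zeta=1$ reads $R(-z)R(az)^a=e^{-(a^2-1)z/6}$.
So $R(z)=e^{-z/6}$, and \eqref{graph} recovers Mumford's relation $12\lambda_1=\kappa_1-\sum\psi_i+\delta$.
\end{ex}

\section{Reconstruction in all genera}

\subsection{A recursive formula for $R$}

\begin{lemma}
Let $\zeta$ have order $m$, let $a\geq3$ be odd with $a\equiv-1\pmod m$, and take $e=1$.
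Then the series $Z_{\zeta^{-1}}$, for all $v_0,\dots,v_a$, determine $R_\zeta$.
\end{lemma}

\begin{proof}
Since $\zeta^{-a}=\zeta$, all $v_i$ lie in $W_\zeta$.
The constant term of $Z_{\zeta^{-1}}$ is the symmetric form $t(v_0,\dots,v_a)=\theta(u\,v_0\cdots v_a)$, and
\[Z_{\zeta^{-1}}(z/m)=t\big(R_\zeta(-z)v_0,R_\zeta(az)v_1,\dots,R_\zeta(az)v_a\big).\]
Write $R_\zeta=\sum r_jz^j$, and suppose that $r_0,\dots,r_{j-1}$ are known.
Set $t_i=t(v_0,\dots,r_jv_i,\dots,v_a)$.
The coefficient of $z^j$ gives $(-1)^jt_0+a^j(t_1+\cdots+t_a)$.
Permuting the inputs, we know
\[(-1)^jt_i+a^j\sum_{k\neq i}t_k,\qquad i=0,\dots,a.\]
The matrix of this system has eigenvalues $a^{j+1}+(-1)^j$ and $(-1)^j-a^j$, which are nonzero.
So $t_0$ is known.
By Lemma 1.3 the form $t$ is nondegenerate in its first argument, and hence $r_j$ is known.
\end{proof}

\subsection{Proof of Theorem 1}
\

The Fermat traces determine $\eta$, $H$ and the algebras $W$ of all levels.
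So they determine the values $\Phi_b(\zeta)=\theta(u\,v_0\cdots v_a)$, and hence the characters $\Phi_b$.

Given $\zeta$ of order $m$, take $a=2mp-1$ and $b_0=m$.
The ring $\Lambda_\mu\otimes\Z_{(p)}$ is $p$-separated, since it is free over $\Lambda\otimes\Z_{(p)}$.
So the congruences of Theorem 2 determine $Z_{\zeta^{-1}}$, and Lemma 4.1 determines $R_\zeta$.

We now show by induction on $m$ that all classes of level $m$ are determined.
By Proposition 2.1 it suffices to determine each $R_\alpha$.
We have just done this for the generators $\alpha$ of $\Z/m$.
If $r=\gcd(\alpha,m)>1$, then $\mathcal{N}_{g,(\alpha,-\alpha)}$ has a component whose covers have $r$ connected components.
By (A), the class on this component is $\Psi^r$ of a class of level $m/r$, which is known.
As explained after \eqref{stable}, this determines $R_\alpha$.

Lemma 1.2 completes the proof.
\qed

\subsection{Proof of the Corollary}
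\

Let $\Delta\in\Lambda_0$ be the determinant of quantum multiplication by $H$.
By assumption $\Delta\neq0$.
The Adams operations extend to
\[\Lambda=\Lambda_0[(\Psi^r\Delta)^{-1}:r\geq1]\]
as commuting lifts of Frobenius, so $\Lambda$ is a $\lambda$-ring.
By Proposition 1.1 and Lemma 1.1, $\Omega^X$ is a semisimple K-field theory over $\Lambda$.
Choose a prime $p$ that does not divide $\Delta$.
The ring $\Lambda_0/p$ is a domain on which each $\Psi^r$ is injective.
So $p$ divides no $\Psi^r\Delta$, and $\Lambda$ is $p$-separated.
Thus Theorem 1 applies.

The ancestor invariants are super-traces on $\M_{g,n}$ of the classes $\E$ multiplied by powers of the cotangent lines.
The Lefschetz-Kawasaki formula \cite[Proposition 3.1]{Tang1} computes them from the classes $\ch\tr_h\E$.
For $2g-2+n>0$, the descendant invariants with inputs $\mathbf{t}$ equal the ancestor invariants with inputs $[S\mathbf{t}]_+$ \cite[Proposition 2.1]{Tang1}, and $S$ is built from $2$-point invariants of genus $0$.
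\qed

\medskip

If $X^T$ is finite, then the Bia\l ynicki-Birula cells show that our assumptions on $K_T(X)$ hold.
At $Q=0$ we have $H=\lambda_{-1}T^*X$, so $\Delta$ becomes the product of the factors $1-w$ over all cotangent weights $w$ at all fixed points.
This is nonzero modulo every prime.
So $\Lambda$ is $p$-separated for all $p$.

\section{Gluing at roots of unity}

In this section, we prove Theorem 3.

\subsection{Integrality}
\

Let $\sigma$ be an automorphism of $\Q(\mu_\infty)$ that acts on $\mu_m$ as the $k$-th power.
For a connected cover of level $m$ and inputs from $V$, axiom (I) gives $\sigma\Omega(C,h)=\Omega(C,h^k)$.
Both $R_\zeta$ and $Z_\zeta(0)$ are read off from connected covers.
Hence $\sigma Z_\zeta=Z_{\sigma\zeta}$.

Fix $J$, and $b$ prime to $a$.
By interpolation, there is a unique polynomial $Z_{b,J}$ of degree $<bJ$ with
\[Z_{b,J}(\zeta e^z)\equiv Z_\zeta(z)\pmod{z^J}\qquad\text{for all }\zeta\in\mu_b.\]
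By Galois invariance its coefficients lie in $\Lambda\otimes\Q$.

Let $p\nmid a$.
Lift $\Phi_{bp^n}$ to $\Lambda[q]$, and let $\Phi'$ be its remainder modulo $(q^b-1)^J$.
By Theorem 2, the first $J$ Taylor coefficients of $Z_{b,J}-\Phi'$ at all $\zeta\in\mu_b$ lie in $p^{n-c}\Lambda_\mu\otimes\Z_{(p)}$, for some constant $c$.
The inverse of the interpolation matrix does not depend on $n$.
So for large $n$ the coefficients of $Z_{b,J}-\Phi'$ are $p$-integral, and hence so are those of $Z_{b,J}$.

This holds for all $p\nmid a$, so $Z_{b,J}\in\Lambda[1/a][q]$.
These polynomials are compatible as $b$ and $J$ vary, and they define $Z\in\hat\Lambda_a$.
This proves part (1).

\subsection{Analytic continuation}
\

Consider two semisimple theories with the same ordinary CohFT.
Let $m$ be the order of $\zeta$, and take $a=4m-1$ and $e=1$.
The difference $Y\in\hat\Lambda_a$ of the two elements $Z$ has zero expansion at $1$.

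Suppose that $Y$ has zero expansion at $\zeta'\in\mu_m$, and let $\omega\in\mu_m$ have order a power of $p$.
A polynomial representing $Y$ modulo $(q^m-1)^J$ is divisible by $(q-\zeta')^J$ in $\Lambda_\mu[1/a][q]$.
So the coefficient of $(q-\zeta'\omega)^j$ in $Y$ is divisible by $(1-\omega)^{J-j}$ for every $J>j$.
It vanishes, because $\Lambda_\mu[1/a]$ is $p$-separated.
Taking the primes dividing $m$ in turn, we see that $Y$ has zero expansion at $\zeta^{-1}$.
Part (2) now follows from Lemma 4.1.
\qed

\section*{Appendix. Habiro rings of number fields}

Let $\Lambda=\Z[1/\Delta]$ for an integer $\Delta$.
Consider a semisimple theory whose Frobenius algebra is $V=\mathcal{O}_{\mathbb{K}}[1/\Delta]$ for a number field $\mathbb{K}$.
The Adams operations are trivial, so $W_0=\mathbb{K}\otimes\Q(\mu_\infty)$ at every level.
By Lemma 1.3, $W_\zeta$ is an invertible $W_0$-module with a trivialized $m$-th power.
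For $v\in V$, define a collection $f$ of series at roots of unity by $f(\zeta e^z)=R_\zeta(mz)v\in W_\zeta[[z]]$.

Recall the ring $\mathcal{H}_{V[1/a]}|_a$ of \cite[Definition 1.1]{GSWZ}.
It consists of Galois invariant collections $Y_\zeta\in(V[1/a]\otimes\Z[\zeta])[[q-\zeta]]$, for $\zeta$ of order $m$ prime to $a$, that satisfy the following condition.
For each prime $p\nmid a\Delta$, let $\varphi_p$ be the Frobenius of $V\otimes\Z_p$.
Then the series $\varphi_p^{v_p(m)}Y_\zeta$ at $p$-adically close roots of unity are re-expansions of one another.

\begin{prop*}
For every odd $a\geq1$,
\[H^{-(a+1)/2}\,f(q^a)^a\,f(q^{-1})\ \in\ \mathcal{H}_{V[1/a]}|_a.\]
\end{prop*}

\begin{proof}
Denote the left side by $Y$.
It is Galois invariant, as in Section 5.1.
Let $p\nmid a\Delta$.
Let $\Lambda'$ be the ring of Witt vectors of a finite field of characteristic $p$, large enough to split $V$.
Make it a $\lambda$-ring by letting $\Psi^p$ be the Frobenius and $\Psi^\ell$ the identity for primes $\ell\neq p$.
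Extend the theory to $\Lambda'$ by Lemma 1.1.

Each homomorphism $\iota:V\to\Lambda'$ gives an idempotent $e_\iota\in V\otimes\Lambda'$, with $\theta(e_\iota x)=\iota(x/H)$.
At level $m$, the image of $e_\iota$ in $W_0$ is the idempotent of $\Psi^m\iota=\iota\varphi_p^{v_p(m)}$.
So for $e=e_\iota$ and $v_0=\cdots=v_a=v$ we have
\[Z_\zeta=\iota\big(\varphi_p^{v_p(m)}Y_\zeta\big).\]
By Theorem 3, these series are the expansions of one element of $\hat\Lambda'_a$.
As $\iota$ varies, this gives both the $p$-integrality of $Y$ and the required gluing.
\end{proof}

Thus $H^{-1/2}f$ satisfies, for odd $a$, the gluing condition that appears in the definition of the Habiro modules of \cite{GSWZ}.
The Frobenius twist in that condition comes from the Adams operation on free orbits of marked points.
We do not verify the other conditions in that definition, which involve a class in $K_3(\mathbb{K})$.

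\begin{thebibliography}{99}

\bibitem{ACV} D. Abramovich, A. Corti, A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra 31 (2003).

\bibitem{AKU} T. Akita, N. Kawazumi, T. Uemura, \emph{Periodic surface automorphisms and algebraic independence of Morita-Mumford classes}, J. Pure Appl. Algebra 160 (2001).

\bibitem{BL} S. Bai, J. H. Lee, \emph{Quantum Adams operations in quasimap K-theory}, arXiv:2510.09335.

\bibitem{CKW} C. Closset, H. Kim, B. Willett, \emph{Seifert fibering operators in 3d $\mathcal{N}=2$ theories}, JHEP 11 (2018), 004.

\bibitem{GMT} S. Galatius, I. Madsen, U. Tillmann, \emph{Divisibility of the stable Miller-Morita-Mumford classes}, J. Amer. Math. Soc. 19 (2006).

\bibitem{GSWZ} S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, \emph{The Habiro ring of a number field}, arXiv:2412.04241.

\bibitem{WDVV} A. Givental, \emph{On the WDVV equation in quantum K-theory}, Michigan Math. J. 48 (2000).

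\bibitem{Giv01} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

\bibitem{perm9} A. Givental, \emph{Permutation-equivariant quantum K-theory IX. Quantum Hirzebruch-Riemann-Roch in all genera}, arXiv:1709.03180.

\bibitem{Hab} K. Habiro, \emph{Cyclotomic completions of polynomial rings}, Publ. RIMS 40 (2004).

\bibitem{Iha} Y. Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. 123 (1986).

\bibitem{JKK} T. Jarvis, R. Kaufmann, T. Kimura, \emph{Pointed admissible $G$-covers and $G$-equivariant cohomological field theories}, Compos. Math. 141 (2005).

\bibitem{Lee} Y.-P. Lee, \emph{Quantum K-theory I: Foundations}, Duke Math. J. 121 (2004).

\bibitem{Loo} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map}, J. Algebraic Geom. 5 (1996).

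\bibitem{MW} I. Madsen, M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem{Oht} T. Ohtsuki, \emph{A polynomial invariant of integral homology 3-spheres}, Math. Proc. Cambridge Philos. Soc. 117 (1995).

\bibitem{Pan} R. Pandharipande, \emph{Cohomological field theory calculations}, arXiv:1712.02528.

\bibitem{Tang1} D. Tang, \emph{Two reconstruction theorems in permutation equivariant quantum K-theory}, arXiv:2411.07487.

\bibitem{Tang2} D. Tang, \emph{Reconstruction of $g=1$ permutation equivariant quantum K-invariants}, arXiv:2502.06187.

\bibitem{Tel} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem{Tot} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996).

\end{thebibliography}

\end{document}
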